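# Generic nearest points and the Euclidean distortion of orbit spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete flat or elliptic $n$-orbifold embeds in a Euclidean space with distortion $O(n^2\log n)$. This answers a question of Eriksson-Bique, whose bound was $\exp(O(n^4\log n))$. The main step is a sharp bound $O(\sqrt{\log|G|})$ for the quotient of a Euclidean space by a finite group $G$. The previous bound was $O(|G|^{5/2}\sqrt{\log |G|})$. We also settle two open problems on the stability of max filtering for compact groups.

## 1. Introduction

Let a group $\Gamma$ act isometrically, with closed orbits, on a Euclidean space $V$. The quotient $V/\Gamma$ has the metric $d(x,y)=\min_g|x-gy|$. A map $f$ has *distortion* at most $D$ if, for some $a>0$,
$$a\,d(x,y)\le|f(x)-f(y)|\le aD\,d(x,y).$$
Let $c_2(X)$ be the infimal distortion of a map from a metric space $X$ to Hilbert space. The *contortion* $\Upsilon(G)$ of a finite group is the supremum of $c_2(V/G)$ over its finite-dimensional orthogonal representations [BDMQV]. The letters $c,C$ denote positive absolute constants, which may change between occurrences.

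### Previous results

**Orbifolds.** The complete connected flat and elliptic $n$-orbifolds, for $n\ge2$, are the spaces $\mathbb R^n/\Gamma$ with $\Gamma$ discrete and $S^n/G$ with $G$ finite. Eriksson-Bique [EB] embedded them in $\mathbb R^{N(n)}$ with distortion $\exp(O(n^4\log n))$. Among his open problems he suggested that the true growth is polynomial. Flat tori satisfy $c_2\le C\sqrt{n\log n}$ [ART], which improves [HR], and some satisfy $c_2\ge c\sqrt n$ [KN].

**Finite groups.** The best general bound is $\Upsilon(G)\le4e^{3/2}|G|^{5/2}\sqrt{\log(e|G|)}$, due to Mixon and Qaddura [MQ]. See also [BDMQV, An].

**Max filtering.** For compact $G\le O(n)$ put $M(x,p)=\max_g\langle gx,p\rangle$. The *max filter bank* with templates $p_1,\dots,p_m$ is the map $x\mapsto(M(x,p_i))_{i\le m}$ on $\mathbb R^n/G$ [CIMP]. For finite $G$, every injective bank is bi-Lipschitz [BT]. Qaddura [Q] proved that enough generic templates give a bi-Lipschitz bank when all nonzero orbits have the same dimension. His Problem 32 asks whether this holds for every compact group and, following [CIMP], whether every injective bank is bi-Lipschitz.

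### New results

**Theorem A.** Every complete connected flat or elliptic $n$-orbifold, $n\ge2$, embeds in $\mathbb R^{N(n)}$ with distortion at most $Cn^2\log n$. Compact flat $n$-orbifolds satisfy $c_2\le Cn\log n$.

**Theorem B.** Let $G$ be a finite group with $|G|\ge2$.

1. For every orthogonal action on $\mathbb R^n$, the space $\mathbb R^n/G$ embeds in $\mathbb R^{N(n,|G|)}$ with distortion at most $C\sqrt{\log|G|}$.
2. If $G$ is abelian, then $\Upsilon(G)\ge c\sqrt{\log|G|}$. For every $G$ with $|G|\ge3$, we have $\Upsilon(G)\ge c\sqrt{\log|G|/\log\log|G|}$.

For example, $m$-point multisets in $\mathbb R^n$ with the 2-Wasserstein metric embed with distortion $O(\sqrt{m\log m})$. The previous bound independent of $n$ was $O(m^2)$ [DWTFB].

**Theorem C.**

1. Let $G\le O(n)$ be compact, and let $k=n-\max_x\dim Gx$. If $m\ge2k$, then every tuple of $m$ templates outside a semialgebraic set of dimension less than $mn$ gives a bi-Lipschitz bank.
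2. There is a circle action on $\mathbb R^5$ with an injective max filter bank that is not bi-Lipschitz.

We do not determine the best exponent in Theorem A. It lies between $1/2$ and $2$.

### Method

Aizenbud, Carmeli, Gourevitch and Radzivilovski [ACGR] build charts on a quotient from the points of the equivalence classes nearest to an auxiliary point $p$. For each class, the bad $p$ lie in a hypersurface of bounded degree, so finitely many generic $p$ serve all classes. Section 2 applies this idea to pairs of orbits and their limits, and proves Theorem C.

For Theorems A and B we take a Gaussian perturbation of $x$, and we bound the probability that a nearest-point rule fails. The task is then to show that a few noise levels, depending on $x$, serve all pairs of orbits.

Square roots of Gaussian distributions were used for tori in [ART]. Indexing scales by volume growth is the measured descent of [KLMN]. The lower bound adapts the Fourier method of [KN].

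## 2. Proof of Theorem C

**Part 1.** We use standard semialgebraic geometry [BCR]. Compact linear groups are algebraic, so $M$ and $d$ are semialgebraic. Every bank is Lipschitz, because $M(\cdot,p)$ is $|p|$-Lipschitz.

Let $\Sigma$ be the semialgebraic cone consisting of the lexicographically least point of each orbit. We check that $\dim\Sigma=k$. Generators of the invariant ring give a polynomial map $\pi$ whose fibres are the orbits. The orbits of maximal dimension fill a dense open set, whose image has dimension $k$. The closure of this image contains $\pi(\mathbb R^n)$, and $\pi:\Sigma\to\pi(\mathbb R^n)$ is a bijection.

By homogeneity, the set
$$W=\{(x,y,\varepsilon)\in\Sigma^2\times(0,1):d(x,y)=1\}$$
has dimension at most $2k$. For $w=(x,y,\varepsilon)\in W$ put $h_w(p)=M(x,p)-M(y,p)$. The convex function $M(x,\cdot)$ is differentiable almost everywhere, and its gradient at $p$ is the point of $Gx$ nearest to $p$. Hence
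$$|\nabla h_w|\ge d(x,y)=1\quad\text{almost everywhere}.\tag{1}$$

Consider the following $2n+1$ conditions on $(w,p)$:

- $|h_w(p)|\le\varepsilon$;
- for each $i$ and each sign, "$h_w$ is differentiable at $p$ and $\pm\partial_ih_w(p)\ge n^{-1/2}$".

By quantifier elimination, they are determined by the signs of finitely many polynomials $P_a(w,p)$. Let $Q_w$ be the product of those $P_a(w,\cdot)$ that are not identically zero, scaled so that its coefficient vector has norm one. The degree of $Q_w$ is bounded, and $w\mapsto Q_w$ is semialgebraic.

*Claim: if $|h_w(p)|\le\varepsilon$, then $Q_w$ has a zero within distance $2\sqrt n\,\varepsilon$ of $p$.*

Otherwise each condition has constant truth value on that closed ball. Thus $|h_w|\le\varepsilon$ on the ball. By (1), some partial derivative has constant sign and modulus at least $n^{-1/2}$ on the whole ball. Then $h_w$ changes by at least $4\varepsilon$ along a diameter, a contradiction.

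Let $\mathcal Q$ be the set of $Q$ such that $(Q,0)$ lies in the closure of $\{(Q_w,\varepsilon):w\in W\}$. The frontier of a semialgebraic set has smaller dimension than the set, so $\dim\mathcal Q\le2k-1$. All members of $\mathcal Q$ are nonzero.

Suppose a bank has no positive lower Lipschitz bound. Then there are $w_\nu\in W$ with $\varepsilon_\nu\to0$ and $|h_{w_\nu}(p_i)|\le\varepsilon_\nu$ for all $i$. By the claim, a subsequential limit $Q\in\mathcal Q$ of $Q_{w_\nu}$ vanishes at every $p_i$. We count dimensions as in [DG]. Such tuples form a semialgebraic set of dimension at most $2k-1+m(n-1)<mn$. ∎

**Part 2.** Let $U(1)$ act on $\mathbb C^2\oplus\mathbb R$ by $\lambda(x,s)=(\lambda x,s)$. The following six functions form a max filter bank:
$$|x_1|,\quad|x_2|,\quad|x_1+x_2|,\quad|x_1+(a+i)x_2|+s\quad(a=-1,0,1).$$
Suppose $(x,s)$ and $(x',s')$ have the same image. The first three functions show that $x'$ lies in the orbit of $x$ or of $\bar x$. If it lies in the orbit of $x$, then $s'=s$.

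Otherwise $x_2\ne0$ and $u=x_1/x_2$ is not real. The last three functions give
$$s'-s=\frac{4|x_2|\operatorname{Im}u}{|u+a+i|+|u+a-i|}\qquad(a=-1,0,1).$$
The denominator is strictly convex in $a\in\mathbb R$, since at least one of $u\pm i$ is not real. It cannot take the same value three times. So the bank is injective.

For small $t>0$, the orbits of $(1,it,t)$ and $(1,-it,-t)$ are at distance at least $2t$. The first three functions agree on them. The last three equal $\sqrt{(1\mp t)^2+a^2t^2}\pm t=1+O(t^2)$. So the bank is not bi-Lipschitz. ∎

## 3. From noise levels to embeddings

Let $\Gamma$ be a discrete group of isometries of $V=\mathbb R^n$. Let $\xi$ be a standard Gaussian vector, and let $\gamma_{x,\tau}$ denote both the law and the density of $x+\tau\xi$. Define
$$T_\tau(x,y)=\sup_f|\mathbb Ef(x+\tau\xi)-\mathbb Ef(y+\tau\xi)|,\qquad\Delta_\tau=\tau T_\tau,\qquad\Delta_0=0.$$
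The supremum is over invariant Borel functions $f:V\to\mathbb C$ with $|f|\le1$.

Each $T_\tau$ is a pseudometric on $V/\Gamma$ bounded by 2. It is nonincreasing in $\tau$, since Gaussian convolution preserves the class of test functions. Also
$$\|\sqrt{\gamma_{x,\tau}}-\sqrt{\gamma_{y,\tau}}\|_2^2=2-2e^{-|x-y|^2/(8\tau^2)}\le\frac{|x-y|^2}{4\tau^2}.\tag{2}$$
By Cauchy–Schwarz, every Borel set $E$ satisfies
$$\int_E|\gamma_{x,\tau}-\gamma_{y,\tau}|\le\frac{|x-y|}{2\tau}\left(\gamma_{x,\tau}(E)^{1/2}+\gamma_{y,\tau}(E)^{1/2}\right).\tag{3}$$
In particular, $\Delta_\tau\le d$.

**Lemma 1.** For $\tau,\eta>0$ there is a map $\phi_\tau$ from $V/\Gamma$ to the unit sphere of $\mathbb R^{N(n,\eta)}$ such that
$$\Delta_\tau(x,y)-\eta\,d(x,y)\le2\tau|\phi_\tau(x)-\phi_\tau(y)|\le d(x,y).$$

*Proof.* Rescale so that $\tau=1$. Choose representatives with $r=|x-y|=d(x,y)$, and put $h=\gamma_{x,1}-\gamma_{y,1}$. The lower bound is trivial if $r>2/\eta$.

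Write $h$ as the integral of a Gaussian gradient along the segment $[x,y]$. This shows that there are $R,a>0$, depending only on $n$ and $\eta$, such that for $r\le2/\eta$,
$$\int_{|p-x|>R}|h|\le\frac{\eta r}4,\qquad\int_V\sup_{|p'-p|\le2a}|h(p')-h(p)|\,dp\le\frac{\eta r}4.\tag{4}$$

Partition $V/\Gamma$ into Borel cells according to the nearest point of a maximal $a$-separated set. The cells have diameter at most $2a$. Lifting to $V$ shows that a ball of radius $2R+2a$ contains at most $N(n,\eta)$ points of this set. We can therefore colour the cells greedily with $N$ colours so that the cells meeting any given ball of radius $R$ have distinct colours.

Let $\pi_i(x)$ be the probability that $x+\xi$ has colour $i$, and put $\phi_1(x)=(\sqrt{\pi_i(x)})_i$. Cauchy–Schwarz gives $\sum_i\sqrt{\pi_i(x)\pi_i(y)}\ge\int\sqrt{\gamma_{x,1}\gamma_{y,1}}$. So (2) gives the upper bound.

For the lower bound put $q(p)=\sum_gh(gp)$, and give $V/\Gamma$ the Lebesgue measure of a fundamental domain. Then $T_1(x,y)=\int|q|$. The second inequality in (4) gives
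$$\sum_{\text{cells }E}\Big|\int_Eq\Big|\ge T_1(x,y)-\frac{\eta r}4.$$
The cells meeting the $R$-ball about $x$ have distinct colours. The other cells carry $|q|$-mass at most $\eta r/4$. Hence
$$2|\phi_1(x)-\phi_1(y)|\ge\sum_i|\pi_i(x)-\pi_i(y)|\ge T_1(x,y)-\tfrac34\eta r.\qquad∎$$

**Proposition 2.** Let $s:V/\Gamma\to[0,\infty)$ be 1-Lipschitz, and let $\eta>0$. There is a map $F_s:V/\Gamma\to\mathbb R^{2N(n,\eta)+1}$ with
$$\tfrac1{24}\Delta_{s(x)}(x,y)-\eta\,d(x,y)\le|F_s(x)-F_s(y)|\le6\,d(x,y).$$

*Proof.* For $k\in\mathbb Z$ put $w_k(t)=\operatorname{dist}(t,\mathbb R\setminus(2^k,2^{k+2}))$. Then $w_k\le\frac32 2^k$, and at most two $w_k$ are nonzero at any $t$. With $e_0,e_1$ orthonormal, define
$$F_s(x)=\Big(s(x),\ \sum_kw_k(s(x))\,\phi_{2^k}(x)\otimes e_{k\bmod2}\Big).$$
In passing from $x$ to $y$, the change of weights moves the sum by at most $4d(x,y)$. The change of the vectors $\phi_{2^k}$ moves it by at most $\frac32d(x,y)$. This proves the upper bound.

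Let $t=s(x)>0$. If $|s(y)-t|\ge t/3$, the first coordinate gives the lower bound, because $T_t\le2$.

Otherwise choose $k$ with $\frac32 2^k\le t\le3\cdot2^k$. Both $s(x)$ and $s(y)$ lie in $(2^k,2^{k+2})$. So one block of $F_s(x)-F_s(y)$ equals $a\phi_{2^k}(x)-b\phi_{2^k}(y)$, with $t/6\le a\le\frac32 2^k$ and $b\ge0$. Unit vectors satisfy $a|u-v|\le|au-bv|+|a-b|\le2|au-bv|$. The block therefore has norm at least
$$\frac a4\left(T_{2^k}(x,y)-\eta2^{-k}d(x,y)\right)\ge\frac t{24}T_t(x,y)-\eta\,d(x,y).\qquad∎$$

## 4. Finite groups: proof of Theorem B(1)

Let the finite group $G$ act orthogonally on $V$. Put
$$\ell_x(g)=|gx-x|,\qquad\kappa(u)=\min(1,e^{1-u^2}),\qquad Z_x(\sigma)=\sum_{g\in G}\kappa(\ell_x(g)/\sigma).$$
The function $\ell_x$ is subadditive, satisfies $\ell_x(g^{-1})=\ell_x(g)$, and obeys $|\ell_x-\ell_y|\le2|x-y|$. Note that
$$\kappa(2u)=e^{-3u^2}\kappa(u)\qquad(u\ge1).\tag{5}$$
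The function $Z_x$ depends only on the orbit of $x$. It is continuous, nondecreasing and at least 1, and it equals $|G|$ for large $\sigma$. For integers $1\le j\le J=\lfloor2\log|G|\rfloor$ define
$$\sigma_j(x)=\inf\{\sigma>0:Z_x(\sigma)\ge e^{j/2}\}.$$

Since $\ell_y/(\sigma+2|x-y|)\le\max(1,\ell_x/\sigma)$, we have $Z_y(\sigma+2|x-y|)\ge Z_x(\sigma)$. So each $\sigma_j$ is 2-Lipschitz on $V/G$. Counting the integers strictly between $2\log Z_x(a)$ and $2\log Z_x(b)$ gives, for $0<a<b$,
$$\#\{j:a<\sigma_j(x)<b\}\ge2\log\frac{Z_x(b)}{Z_x(a)}-1.\tag{6}$$

Fix $\varepsilon=10^{-4}$ and $\delta=10^{-2}$. Let $P$ be the orthogonal projection onto the $G$-fixed subspace.

**Proposition 3.** For all $x,y\in V$,
$$|P(x-y)|^2+\sum_{z\in\{x,y\}}\sum_{j=1}^J\Delta_{\varepsilon\sigma_j(z)}(x,y)^2\ge c\,d(x,y)^2.$$

This implies Theorem B(1). Take $F=(P,F_{\varepsilon\sigma_1},\dots,F_{\varepsilon\sigma_J})$, with $\eta$ a sufficiently small absolute multiple of $J^{-1/2}$. By Proposition 2, $F$ is $\sqrt{1+36J}$-Lipschitz. Proposition 2, applied to $(x,y)$ and to $(y,x)$, together with Proposition 3 gives $|F(x)-F(y)|\ge c\,d(x,y)$.

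To prove Proposition 3, we may assume by invariance and homogeneity that $|x-y|=d(x,y)=1$. Call $\sigma\in(0,\frac14]$ *quiet* if
$$Z_z(\sigma)\le e^{1/(16\sigma^2)}Z_z(\sigma/2)\qquad\text{for both }z=x,y.$$
We use the fact that a half-space at distance $R$ from $u$ has $\gamma_{u,\tau}$-measure at most $e^{-R^2/(2\tau^2)}$.

**Lemma 4.** If $\sigma$ is quiet, then $T_{\sigma/18}(x,y)\ge1$.

*Proof.* Put $t=1/(16\sigma^2)\ge1$, $\tau=\sigma/18$ and $n_z=\#\{g:\ell_z(g)\le\frac14\}$. By (5),
$$e^{-t}Z_z(\sigma)\le Z_z(\sigma/2)\le n_z+e^{-3t}Z_z(\sigma).$$
Hence $n_z\ge e^{-2t}Z_z(\sigma)$.

Let $S_z$ be a maximal subset of $Gz$ with mutual distances greater than $\frac12$. Put
$$\Omega=\{p:\operatorname{dist}(p,S_x)<\operatorname{dist}(p,S_y)\}.$$
Fix $u\in Gx$. Choose $a\in S_x$ with $|a-u|\le\frac12$, and $u'\in Gy$ with $|u-u'|=1$.

The complement of $\Omega$ is covered by the half-spaces $\{p:|p-b|\le|p-a|\}$, for $b\in S_y$. Put $R_b=|b-u|\ge1$. The half-space of $b$ is at distance at least $(R_b-\frac12)/2\ge R_b/4$ from $u$.

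The sets $\{g:|gy-b|\le\frac14\}$, for $b\in S_y$, are disjoint and have $n_y$ elements each. For $g$ in the set of $b$ we have $|gy-u'|\le9R_b/4$, and so
$$\frac{R_b^2}{32\tau^2}=\frac{81R_b^2}{8\sigma^2}\ge81t+\frac{|gy-u'|^2}{\sigma^2}.$$
Therefore
$$\gamma_{u,\tau}(V\setminus\Omega)\le\frac{e^{-81t}}{n_y}\sum_ge^{-|gy-u'|^2/\sigma^2}\le e^{-81t}\frac{Z_y(\sigma)}{n_y}\le e^{-79}.$$
Symmetrically, $\gamma_{v,\tau}(\Omega)\le e^{-79}$ for all $v\in Gy$. Take the $G$-average of $2\cdot\mathbf 1_\Omega-1$ as the test function. ∎

**Lemma 5.** Let $S\ge100$, and suppose that no $\sigma_j(z)$ lies in $(\delta,S)$. Then $H=\{g:\ell_z(g)\le4\delta\}$ is a subgroup, $|H|>Z_z(S)/2$, and $\ell_z(g)>S-1$ for all $g\notin H$.

*Proof.* Put $B=\{g:\ell_z(g)\le2\delta\}\subseteq H$. By (6) and (5),
$$e^{-1/2}Z_z(S)\le Z_z(\delta)\le|B|+e^{-3}Z_z(S).$$
Thus $|B|>Z_z(S)/2\ge\frac12\#\{g:\ell_z(g)\le S\}$. If $\ell_z(g)\le S-1$, then $B$ and $gB$ both lie in $\{\ell_z\le S\}$, so they meet. It follows that $g\in BB^{-1}\subseteq H$. In particular, $H$ is closed under products. ∎

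*Proof of Proposition 3.* At least one of the following cases occurs.

**Case 1: some $\sigma=2^{-i}\le\frac14$ is not quiet.** All small $\sigma$ are quiet, since $1\le Z_z\le|G|$. Take the smallest dyadic $\sigma$ that is not quiet. Then $\sigma/2$ is quiet, so $T_\tau(x,y)\ge1$ for $\tau\le\sigma/36$.

By (6), for one $z\in\{x,y\}$ at least $2/(16\sigma^2)-1\ge1/(16\sigma^2)$ indices $j$ satisfy $\sigma/2<\sigma_j(z)<\sigma$. Each contributes at least $(\varepsilon\sigma/2)^2$. The sum is at least $\varepsilon^2/64$.

**Case 2: $\frac14$ is quiet and some $\sigma_j(x)$ or $\sigma_j(y)$ lies in $(\delta,100)$.** Here $T_\tau(x,y)\ge1$ for $\tau\le1/72$. The corresponding term is at least $(\varepsilon\delta)^2$.

**Case 3: no $\sigma_j(x)$ or $\sigma_j(y)$ lies in $(\delta,100)$.** Lemma 5 gives a subgroup for $x$ and a subgroup for $y$. They coincide, since $|\ell_x-\ell_y|\le2$. Call this subgroup $H$.

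Let $\bar x,\bar y$ be the $H$-averages of $x,y$. Then $|x-\bar x|,|y-\bar y|\le4\delta$, and $r=|\bar x-\bar y|$ lies in $[0.92,1]$. If $H=G$, then $|P(x-y)|=r$ and we are done.

Suppose $H\ne G$. Some $\sigma_j(x)$ exceeds $\delta$, since otherwise Lemma 5 would apply for every $S\ge100$ and force $H=G$. Let $S$ be the least such value. Then $S\ge100$, and Lemma 5 applies to $x$ and $S$. Put $\tau=S/100\ge1$ and
$$D=\{p:|p-\bar x|<|p-g\bar x|\text{ for all }g\notin H\}.$$
This is the set of $p$ whose unique nearest point in $G\bar x$ is $\bar x$.

The complement of $D$ is a union of half-spaces, one for each coset $gH\ne H$. Write $\ell=\ell_x(g)>S-1$. The half-space of $gH$ is at distance at least $(\ell-8\delta)/2-1\ge\ell/4$ from both $\bar x$ and $\bar y$. Moreover, $\ell^2/(32\tau^2)\ge300+\ell^2/S^2$. So both $\gamma_{\bar x,\tau}$ and $\gamma_{\bar y,\tau}$ give $V\setminus D$ measure at most
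$$e^{-300}Z_x(S)/|H|\le2e^{-300}.$$

Put $h=\gamma_{\bar x,\tau}-\gamma_{\bar y,\tau}$. Both $h$ and $D$ are $H$-invariant, and the translates $gD$, for $gH\in G/H$, are disjoint. Hence the restriction of $\operatorname{sign}h$ to $D$ extends to a $G$-invariant test function. We have
$$\int|h|=2\,\mathbb P\big(|\xi_1|\le r/(2\tau)\big)\ge0.7\,r/\tau.$$
With (3), this gives
$$T_\tau(\bar x,\bar y)\ge\int|h|-2\int_{V\setminus D}|h|\ge0.6\,r/\tau.$$
Since $\Delta_\tau\le d$, we obtain $\Delta_\tau(x,y)\ge0.6r-8\delta\ge0.4$. Finally $\varepsilon S=\tau/100$, so monotonicity of $T$ gives $\Delta_{\varepsilon S}(x,y)\ge0.004$. ∎

## 5. Flat and elliptic orbifolds

### The abelian case

Let $V=\mathbb R^k\oplus\mathbb C^{n-k}$. Let $u\in\mathbb R^n$ act by adding $u_j$ to $x_j$ for $j\le k$, and by multiplying $x_j$ by $e^{iu_j}$ for $j>k$. Let $\Lambda\subset\mathbb R^n$ be a lattice of full rank containing $0\oplus2\pi\mathbb Z^{n-k}$. It acts on $V$ through a discrete group.

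**Proposition 6.** $V/\Lambda$ embeds in $\mathbb R^{N(n)}$ with distortion at most $Cn^{3/2}\sqrt{\log 2n}$.

We use Banaszczyk's transference theorem [Ba]. If $L$ is a lattice of full rank in an $n$-dimensional Euclidean space and $u\notin L$, then some nonzero $v$ in the dual lattice satisfies
$$\operatorname{dist}(\langle v,u\rangle,\mathbb Z)\ge c\,|v|\operatorname{dist}(u,L)/n.$$

*Proof.* Put $\rho_j(x)=1$ and $\theta_j(x)=x_j$ for $j\le k$. Put $\rho_j(x)=|x_j|$ and $\theta_j(x)=\arg x_j$ for $j>k$. We work on the dense set of full measure where all $\rho_j>0$. Lipschitz functions and distance estimates extend to $V$ by continuity.

Let $\Lambda^*=\{w:\langle w,\Lambda\rangle\subseteq2\pi\mathbb Z\}$. Its elements have $w_j\in\mathbb Z$ for $j>k$. For $w\in\Lambda^*$, the function $\chi_w(x)=e^{i\langle w,\theta(x)\rangle}$ is invariant. Define
$$\|w\|_x^2=\sum_jw_j^2/\rho_j(x)^2.$$

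*The embedding.* For nonzero $w\in\Lambda^*$, the function $x\mapsto1/\|w\|_x$ is 1-Lipschitz. Indeed, put $a_j=|w_j|/(\rho_j\|w\|_x)$, so that $\sum a_j^2=1$. For $j>k$, the derivative in $\rho_j$ is zero if $w_j=0$, and is $a_j^3/|w_j|\le a_j$ otherwise.

Let $\lambda_1(x)\le\dots\le\lambda_n(x)$ be the successive minima of $(\Lambda^*,\|\cdot\|_x)$. Then $1/\lambda_i(x)$ is the maximum, over linearly independent $i$-tuples in $\Lambda^*$, of the least value of $1/\|w\|_x$ in the tuple. So it is invariant and 1-Lipschitz. Define
$$s_{i,l}=\frac1{5\cdot2^l\lambda_i}\qquad(1\le i\le n,\quad l\in\mathbb Z,\quad1\le2^l<4\sqrt n).$$
Let $F=(\rho,(F_{s_{i,l}})_{i,l})$, with $\eta$ a sufficiently small absolute multiple of $1/n$. Then $F$ is $C\sqrt{n\log2n}$-Lipschitz. By Proposition 2, it suffices to prove
$$|\rho(x)-\rho(y)|+\max_{i,l}\Delta_{s_{i,l}(x)}(x,y)\ge c\,d(x,y)/n.\tag{7}$$

Let $y'$ satisfy $\rho(y')=\rho(x)$ and $\theta(y')=\theta(y)$. Then $|y-y'|=|\rho(x)-\rho(y)|$. Replacing $y$ by $y'$ changes $d(x,y)$ and each $\Delta_\tau(x,y)$ by at most this amount. So it suffices to prove (7) when $y=u\cdot x$ for some $u\in\mathbb R^n\setminus\Lambda$.

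*Choosing a character.* The function $\psi(w)=|\chi_w(x)-\chi_w(y)|=|1-e^{i\langle w,u\rangle}|$ is subadditive. The distance $d(x,y)$ is at most the distance from $u$ to $\Lambda$ in the norm $(\sum\rho_j(x)^2u_j^2)^{1/2}$, which is dual to $\|\cdot\|_x$. Transference gives a nonzero $w\in\Lambda^*$ with
$$\psi(w)\ge\alpha\|w\|_x,\qquad\alpha=c\,d(x,y)/n.$$

Let $i$ be maximal with $\lambda_i=\lambda_i(x)\le\|w\|_x$, and put $b=\sqrt n\,\lambda_i$. We claim that some $w'\in\Lambda^*$ and some admissible $l$ satisfy
$$\|w'\|_x\le2^l\lambda_i,\qquad\psi(w')\ge\alpha2^l\lambda_i/8.\tag{8}$$
If $\|w\|_x\le b$, take $w'=w$ and choose $l$ with $\|w\|_x\le2^l\lambda_i<2\|w\|_x$.

Otherwise choose $i$ independent vectors of $\Lambda^*$ of norm at most $\lambda_i$. Their span contains $w$, by maximality of $i$. Independent random rounding of coefficients shows that every point of this span is within $b/2$ of $\Lambda^*$. Cut the segment $[0,w]$ into $K=\lceil\|w\|_x/b\rceil\le2\|w\|_x/b$ equal pieces, and round the interior division points. This writes $w$ as a sum of $K$ lattice vectors of norm at most $2b$. By subadditivity, one of them, $w'$, has $\psi(w')\ge\alpha b/2$. Choose $l$ with $2b\le2^l\lambda_i<4b$. This proves (8).

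*Testing with the character.* Put $\tau=s_{i,l}(x)$. Let $\beta=\theta(x+\tau\xi)-\theta(x)$, with angular coordinates taken in $(-\pi,\pi]$. Its coordinates are independent and symmetric, and their law depends only on $\tau$ and $\rho(x)$. Since $|\arg(1+\zeta)|\le\pi|\zeta|$, we have $\mathbb E\beta_j^2\le2\pi^2\tau^2/\rho_j(x)^2$. Thus, for both $z=x,y$,
$$\mathbb E\chi_{w'}(z+\tau\xi)=\mu\,\chi_{w'}(z),\qquad\mu=\mathbb E\cos\langle w',\beta\rangle\ge1-\pi^2\tau^2\|w'\|_x^2\ge\tfrac12.$$
Hence $\Delta_\tau(x,y)\ge\tau\psi(w')/2\ge\alpha/80$. This proves (7). ∎

### Proof of Theorem A

We use three known results.

- **Bieberbach** [R, §5.4]. A discrete group $\Gamma$ of isometries of $\mathbb R^n$ is virtually abelian. It preserves an affine subspace $E$ on which it acts as a crystallographic group. The translations in $\Gamma|_E$ form a lattice of full rank and finite index.
- **Minkowski.** A finite subgroup of $GL_k(\mathbb Z)$ has order at most $(2k)!$.
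- **Jordan–Collins** [Co]. A finite subgroup of $GL_n(\mathbb C)$ has a normal abelian subgroup of index at most a constant $I_n$. One can take $I_n=(n+1)!$ for $n\ge71$.

Let $K\le O(n)$ be the closure of the group of linear parts of $\Gamma$. It is virtually abelian, so its identity component $K^0$ is a torus. We first extend the Jordan bound to $K$.

Put $m=|K/K^0|$. The extension class in $H^2(K/K^0,K^0)$ is killed by $m$. Since $K^0$ is divisible, the class comes from the finite $m$-torsion subgroup $K^0[m]$. Thus $K=K^0L$ for some finite subgroup $L$. The finite groups $K^0[i!]L$ increase with $i$ and have dense union. Each has a normal abelian subgroup of index at most $I_n$, and such subgroups restrict to such subgroups of the earlier groups. By König's lemma the union has one too. Its closure $B$ is normal and abelian, with $[K:B]\le I_n$.

Put the origin in $E$. Let $A$ consist of the elements of $\Gamma$ that act on $E$ by translations and have linear part in $B$. Then $A$ is normal, and $Q=\Gamma/A$ satisfies
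$$\log|Q|\le\log\big(I_n(2n)!\big)\le Cn\log n.$$

The group $A$ acts on $E^\perp$ by commuting orthogonal maps. These are simultaneously diagonal in an orthonormal basis of $E^\perp\otimes\mathbb C$. So $A$ is a discrete cocompact subgroup of $\mathbb R^k\times U(1)^{n-k}$, where $k=\dim E$. Its preimage in $\mathbb R^n$ is a lattice $\Lambda$ as in Proposition 6. The space $X=\mathbb R^n/A$ embeds isometrically in $(E\oplus(E^\perp\otimes\mathbb C))/\Lambda$. We obtain $f:X\to\mathbb R^N$ with distortion at most $Cn^{3/2}\sqrt{\log n}$, where $N$ depends only on $n$.

Now argue as in [BDMQV]. The map
$$x\mapsto|Q|^{-1/2}(f(qx))_{q\in Q}$$
has the same Lipschitz bounds as $f$, and it is equivariant for a permutation action of $Q$. Minimizing over $Q$ shows that the induced map $\mathbb R^n/\Gamma=X/Q\to\mathbb R^{N|Q|}/Q$ has these bounds too. Compose it with the embedding of Theorem B(1). The distortion is at most
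$$Cn^{3/2}\sqrt{\log n}\cdot\sqrt{n\log n}=Cn^2\log n,$$
and the target dimension is bounded in terms of $n$.

An elliptic orbifold $S^n/G$ embeds in $\mathbb R^{n+1}/G$ with distortion at most $\pi/2$. So the elliptic case follows.

Finally, if $\Gamma$ is cocompact, take $A$ to be its translation lattice. Then $|Q|\le(2n)!$, and $c_2(X)\le C\sqrt{n\log n}$ by [ART]. The inequality $c_2(X/Q)\le\Upsilon(Q)\,c_2(X)$, proved in [BDMQV] for every isometric action of a finite group, gives $c_2(X/Q)\le Cn\log n$. ∎

## 6. Sharpness: proof of Theorem B(2)

Let $A$ be a finite abelian group, and put $a=\log|A|$. Since $\Upsilon\ge1$, we may assume that $a$ is large. Write the dual group $\hat A$ additively.

*A subgroup with large multiples.* Start with $B=\hat A$. Whenever an integer $g\ge1$ satisfies $1<|gB|<\exp(ag^{-3/2}/6)$, replace $B$ by $\{\chi\in B:g\chi=0\}$, which has index $|gB|$. Each $g$ is used at most once. Since $\sum g^{-3/2}<3$, the final $B$ has index less than $e^{a/2}$ in $\hat A$. Its exponent $q$ is therefore at least 2, and
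$$|gB|\ge\exp(ag^{-3/2}/6)\qquad(1\le g<q).$$

*Characters with no short relation.* Put $n=\lceil8a\rceil$, and choose $\chi_1,\dots,\chi_n\in B$ independently and uniformly. Call $m\in\mathbb Z^n\setminus\{0\}$ a *relation* if all $|m_i|\le q/2$ and $\sum m_i\chi_i=0$. If $\gcd(m_1,\dots,m_n)=g$, then $\sum m_i\chi_i$ is uniform on $gB$.

For $0<t\le\frac12$,
$$\#\{v\in\mathbb Z^n:|v|^2\le tn\}\le t^{-tn}\Big(\sum_{j\in\mathbb Z}t^{j^2}\Big)^n\le t^{-tn}(1+4t)^n\le\exp(4nt^{3/4}).$$
Choose an absolute constant $b\in(0,\frac12]$ with $4nb^{3/4}\le a/12$. Apply the estimate to $v=m/g$ with $t=b/g^2$. The expected number of relations with $|m|^2\le bn$ is at most
$$\sum_{g\le\sqrt n}\exp(-ag^{-3/2}/12)\le\sqrt n\exp(-an^{-3/4}/12)<1.$$
Fix characters with no such relation, and let $A$ act on $\mathbb C^n$ through them.

*The Fourier estimate.* Let $\Omega\subset\mathbb C^n$ be the invariant set of vectors whose entries are $q$-th roots of unity. Let $x,y\in\Omega$ be independent and uniform. For $h\in A$, the variable $\operatorname{Re}\langle x,hy\rangle$ is a sum of $n$ independent centred variables in $[-1,1]$. By Hoeffding's lemma, its maximum over $h$ has expectation at most $\sqrt{2na}\le n/2$. Hence $\mathbb E\,d(x,y)^2\ge n$.

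Let $f$ be an invariant map from $\Omega$ to a Hilbert space, with $d(x,y)\le|f(x)-f(y)|\le D\,d(x,y)$. Expand $f(x)=\sum_m\hat f(m)x^m$, with $-q/2<m_i\le q/2$. By invariance, $\hat f(m)=0$ unless $m$ is zero or a relation.

Put $\omega=e^{2\pi i/q}$, so that $|\omega^{m_j}-1|\ge\frac2\pi|m_j||\omega-1|$. Multiplying one coordinate of $x$ by $\omega$ moves $f(x)$ by at most $D|\omega-1|$. Summing over coordinates and using Parseval's identity gives
$$nD^2\ge\frac4{\pi^2}\sum_m|m|^2|\hat f(m)|^2\ge\frac{2bn}{\pi^2}\,\mathbb E|f(x)-f(y)|^2\ge\frac{2bn^2}{\pi^2}.$$
Thus $c_2(\Omega/A)\ge c\sqrt a$, which proves the abelian case.

*General groups.* By Sabatini [S], every finite group $G$ with $|G|\ge3$ has a nilpotent subgroup $L$ of class at most 2 with $\log|L|\ge c\log|G|/\log\log|G|$. Both $[L,L]$ and $L/[L,L]$ are abelian. So some subgroup $H\le G$ has an abelian quotient $A$ with $|A|\ge|L|^{1/2}$.

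View the representation $W=\mathbb C^n$ of $A$ constructed above as a representation of $H$. Consider the $H$-equivariant map
$$W\to\operatorname{Ind}_H^GW\oplus\mathbb R^{G/H},\qquad x\mapsto(x,Re_H).$$
Elements of $G\setminus H$ move the second component by $\sqrt2R$. For large $R$, the finite space $\Omega/A$ therefore embeds isometrically in the quotient of this representation by $G$. Hence $\Upsilon(G)\ge c\sqrt{\log|A|}$, as required. ∎
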